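# Finite groups of birational transformations in large characteristic, and a separable form of Ledet's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be an infinite field of characteristic $p>(22d)^{d2^d}$. We prove that a finite $p$-group embeds in the Cremona group $\mathrm{Cr}_d(k)$ if and only if its Frattini series has length at most $d$. This proves Dolgachev's conjecture on elements of $p$-power order in every dimension, for $p$ in this range. It also computes the essential dimension of finite $p$-groups with respect to separable compressions, for large $p$, and gives the value conjectured by Ledet for cyclic groups. In the same range we prove that $\mathrm{Cr}_d(k)$ is $p$-Jordan. In characteristic zero we obtain an explicit Jordan constant in every dimension. We use no resolution of singularities, minimal model program or boundedness of Fano varieties.

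## 1. Introduction

### Background

Let $G$ be a finite $p$-group and $V$ a faithful representation of $G$ over a field $k$ of characteristic $p$. The essential dimension $\mathrm{ed}_k(G)$ is the least transcendence degree of a $G$-stable field $k\subseteq F\subseteq k(V)$ on which $G$ acts faithfully.

Ledet [Le] proved that $\mathrm{ed}_k(\mathbb Z/p^n)\le n$ and conjectured equality. Tân [Ta] extended such upper bounds to all smooth unipotent groups. The best known lower bound for $\mathbb Z/p^n$ is $2$, and the conjecture is open for every $n\ge3$ [BRV, Shu]. The usual methods fail because the essential dimension at $p$ is at most $1$ [RV].

The field $F$ is unirational, so one needs restrictions on finite groups acting on unirational varieties in characteristic $p$. Even for $\mathrm{Cr}_d(k)=\mathrm{Bir}(\mathbb P^d_k)$, little was known.

* Dolgachev conjectured that $\mathrm{Cr}_d(k)$ has no element of order $p^{d+1}$ [D2]. He proved this for $d=2$ [D1].
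* Hu asked whether $\mathrm{Cr}_d(k)$ is *$p$-Jordan* [Hu, Question 1.11]. This means that there are constants $J,e$ such that every finite subgroup $G$ has a normal abelian subgroup of order prime to $p$ and index at most $J|G|_p^e$. Here $|G|_p$ is the $p$-part of $|G|$. Chen and Shramov [CS] proved this for $d=2$, after Serre [Se] had treated groups of order prime to $p$.
* In characteristic zero, the Jordan property was proved for all $d$ by Prokhorov and Shramov [PS1], using Birkar's theorem [Bi]. Explicit constants are known for $d\le3$ [Se, PS2]. In arbitrary dimension there are explicit results for groups of prime power order; see [Ha].

To my knowledge, neither of the first two problems had been settled for any pair $(d,p)$ with $d\ge3$, and no explicit Jordan constant was known for $d\ge4$. Recent work on threefolds of Fano type [Ji] may offer another route when $d=3$.

### Results

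Put $N(0)=1$ and
$$N(d)=(22d)^{d\,2^d}\qquad(d\ge1).$$
For a finite $p$-group $G$, set $\Phi^0=G$ and $\Phi^{i+1}=(\Phi^i)^p[\Phi^i,\Phi^i]$. The *Frattini length* $\ell(G)$ is the least $i$ with $\Phi^i=1$. For example, $\ell(\mathbb Z/p^n)=n$.

Varieties are geometrically integral. We write SRC for "geometrically separably rationally connected". Rational varieties and separably unirational varieties are SRC.

**Theorem A.** *Let $X$ be an SRC variety of dimension $d$ over a field $k$ of characteristic $p>N(d)$. Every finite $p$-subgroup $G\subset\mathrm{Bir}(X)$ satisfies $\ell(G)\le d$. In particular, $\mathrm{Bir}(X)$ has no element of order $p^{d+1}$.*

*If moreover $k$ is infinite, a finite $p$-group $G$ embeds in $\mathrm{Cr}_d(k)$ if and only if $\ell(G)\le d$.*

Define $\mathrm{ed}^{\rm sep}_k(G)$ like $\mathrm{ed}_k(G)$, with the extra condition that $k(V)/F$ be separable.

**Theorem B.** *Let $G\neq1$ be a finite $p$-group and $k$ a field of characteristic $p>N(\ell(G)-1)$. Assume that $k$ is infinite or $G$ is cyclic. Then, for every faithful $V$,*
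$$\mathrm{ed}^{\rm sep}_k(G)=\ell(G).$$
*In particular, $\mathrm{ed}^{\rm sep}_k(\mathbb Z/p^n)=n$ for $p>N(n-1)$.*

**Theorem C.** *Let $X$ be an SRC variety of dimension $d$ over $k$, and let $G\subset\mathrm{Bir}(X)$ be finite.*

1. *If $\operatorname{char}k=p>N(d)$, then $G$ has an abelian subgroup of order prime to $p$ and index at most $J_d|G|_p^3$, where $J_d$ depends only on $d$. Consequently $\mathrm{Bir}(X)$ is $p$-Jordan.*
2. *If $\operatorname{char}k=0$, or if $\operatorname{char}k=p>N(d)$ and $p\nmid|G|$, then $G$ has a normal abelian subgroup of index at most $((N(d)+2)!)^{2d}$.*

Part 2 also makes effective the lower bounds on essential dimension in characteristic zero that Reichstein [Re] deduced from the Jordan property.

All three theorems follow from a structure theorem.

**Theorem D.** *Let $k$ be algebraically closed of characteristic $p>N(d)$. Let $K$ be the function field of a separably uniruled variety of dimension $d\ge1$, and let $G\subset\mathrm{Aut}_k(K)$ be finite. There are a $G$-stable field $k\subseteq K_1\subsetneq K$ and a $G$-stable $K_1$-subspace $E\subset K$ such that:*

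1. *$K/K_1$ is regular, that is, separable with $K_1$ algebraically closed in $K$;*
2. *$\dim_{K_1}E\le N(d)$;*
3. *the linear system $E$ defines a projective $K_1$-variety of degree at most $N(d)$ with function field $K$.*

**What is not proved.** Ledet's conjecture allows $k(V)/F$ to be inseparable, and we do not settle that case. Nor do we treat $0<p\le N(d)$. Section 9 explains both restrictions.

### Method

Termination of adjunction gives a $G$-stable birational adjoint system with bounded local positivity (§3). Derivatives of its sections have controlled poles (§4). This forces the base locus of the very singular sections to have bounded degree (§5) and to be the fibre of a fibration (§6).

Termination of adjunction is the classical method of Castelnuovo and Enriques. Lemma 3.1 adapts the Frobenius argument of Mustață and Schwede [MS]. In characteristic zero, differentiating singular sections to obtain fibrations goes back to Ein–Küchle–Lazarsfeld [EKL], Nakamaye, and Hwang–Keum [HK]. They differentiate in the position of the singular point, which is not enough in characteristic $p$. We also differentiate along the variety, using operators with bounded poles in the spirit of Demailly and Siu. A count modulo Frobenius powers then bounds the degree of the fibres, including their multiplicity.

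## 2. Conventions

In §§2–6, $k$ is algebraically closed of characteristic $p>0$. The field $K/k$ is finitely generated of transcendence degree $d\ge1$, and $G\subset\mathrm{Aut}_k(K)$ is finite. Unmarked tensor products are over $k$. For an ideal $\mathfrak a$ and $q=p^e$, the ideal $\mathfrak a^{[q]}$ is generated by the $q$-th powers of the elements of $\mathfrak a$.

### Rational curves

We follow [Ko, IV.1 and IV.3]. The field $K$ is *separably uniruled* if it has a finite separable extension $F(\xi)$, with $k\subseteq F$ and $\xi$ transcendental over $F$. A variety $X$ is *SRC* if there is a rational map $u:Y\times\mathbb P^1\dashrightarrow X$ such that the induced map
$$Y\times\mathbb P^1\times\mathbb P^1\dashrightarrow X\times X$$
is dominant and separable. This depends only on the function field. By definition, if $K$ is SRC and $K/K_1$ is separable, then $K_1$ is SRC.

An SRC variety of dimension $d\ge1$ is separably uniruled. Indeed, after removing a power of the Frobenius of $\mathbb P^1$, we may assume that $u$ has nonzero derivative along $\mathbb P^1$. Since $u$ is generically smooth, its restriction to $Y'\times\mathbb P^1$ is generically étale for a suitable $Y'\subseteq Y$ of dimension $d-1$.

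### Divisors

Let $\mathcal V$ be the set of normalized discrete valuations of $K/k$ whose residue field has transcendence degree $d-1$. Each valuation ring $\mathcal O_v$ is essentially smooth over $k$. The lattice $\Omega^d_{\mathcal O_v/k}\subset\Omega^d_{K/k}$ therefore defines the order $v(\theta)$ of a $d$-form $\theta$.

A *divisor* will mean a b-divisor: a function $D:\mathcal V\to\mathbb Z$ that is nonzero on only finitely many prime divisors of each normal projective model. The space
$$H^0(D)=\{f\in K: v(f)+D(v)\ge0\text{ for all }v\in\mathcal V\}$$
is finite-dimensional. It is $G$-stable if $D$ is $G$-invariant.

Fix a nonzero $d$-form $\eta$ pulled back from $K^G$. It defines a $G$-invariant canonical divisor $\kappa(v)=v(\eta)$.

For a nonzero finite-dimensional $k$-subspace $U\subset K$, put $D_U(v)=-\min_{u\in U}v(u)$. Then $U\subseteq H^0(D_U)$. Call $U$ *birational* if the ratios of its elements generate $K$ over $k$. We shall use:
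$$H^0(D)\text{ birational}\ \Longrightarrow\ H^0(\kappa+(d+1)D)\ne0.\tag{2.1}$$
To see this, choose $u_0,\dots,u_d\in H^0(D)$ such that
$$\theta=u_0^{d+1}\,\mathrm d(u_1/u_0)\wedge\dots\wedge \mathrm d(u_d/u_0)\ne0.$$
This expression is alternating in $u_0,\dots,u_d$. For a given $v$ we may thus assume that $v(u_0)$ is minimal, and we get $v(\theta)\ge-(d+1)D(v)$. So $\theta/\eta$ is the required section.

### The diagonal

Let $A=K\otimes K$, viewed as a $K$-algebra through the first factor. It is a Noetherian domain, essentially smooth over $k$. Let $\Delta$ be the kernel of multiplication. Then $A_\Delta$ is a regular local ring of dimension $d$ with residue field $K$.

A subspace $U\subset K$ *separates $s$-jets* if $K\otimes U\to A/\Delta^{s+1}$ is onto.

**Definition.** Let $t\ge1$ be an integer. A divisor $D$ is *$t$-positive* if $H^0(D)\ne0$ and, for some $m\ge1$, the space $H^0(mD)$ is birational and
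$$(K\otimes H^0(mD))\cap\Delta^{tm}$$
generates a $\Delta$-primary ideal of $A_\Delta$.

If $U$ is birational and separates $t$-jets, then $D_U$ is $t$-positive, by Nakayama's lemma.

A *generic point* is a $k$-embedding $x:K\to\mathbb K$ into an algebraically closed field. For any projective model $X$ of $K$, it is a smooth point of $X_{\mathbb K}$. Its local ring $\mathcal O_x$ is a localization of $\mathbb K\otimes K$, so every nonzero element of $K$ is a unit there. Moreover,
$$\mathcal O_x/\mathfrak m_x^n=\mathbb K\otimes_{x,K}A/\Delta^n.\tag{2.2}$$

## 3. An adjoint system with bounded positivity

**Lemma 3.1.** *Let $s\ge1$ and $t=2(s+d)+3$. If $D$ is $t$-positive, then $H^0(\kappa+D)$ is birational and separates $s$-jets.*

*Proof.* Choose $m$ as in the definition. Put $V=H^0(mD)$, and let $X$ be the projective model defined by $V$. Let $x_1\ne x_2$ be any two generic points with values in $\mathbb K=\overline K$.

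*Step 1: jets of high powers of $V$.* The hyperplane sections of $X_{\mathbb K}$ of multiplicity at least $tm$ at $x_i$ have $x_i$ as an isolated common zero. Hence every integral curve $C$ satisfies $\deg C\ge tm\cdot\mathrm{mult}_{x_i}C$.

Blow up both points. Let $\Sigma$ be the exceptional divisor and $L$ the pullback of the hyperplane class. Then $L-\frac{tm}2\Sigma$ is nef, while $L-\varepsilon\Sigma$ is ample for small $\varepsilon>0$. Therefore $L-\tau\Sigma$ is ample for $\tau=m(s+d+1)$.

Serre vanishing on the blow-up gives $H^1(X_{\mathbb K},\mathfrak m_{x_1}^{n\tau}\mathfrak m_{x_2}^{n\tau}(n))=0$ for $n\gg0$. Let $V^n$ be the span of the $n$-fold products of elements of $V$. It follows that, for $n\gg0$, the map
$$\mathbb K\otimes V^n\longrightarrow\bigoplus_{i=1,2}\mathcal O_{x_i}/\mathfrak m_{x_i}^{n\tau}$$
is onto.

*Step 2: passing to degree $q=p^e$.* Choose nonzero $f\in H^0(D)$ and, by (2.1), nonzero $g\in H^0(\kappa+(d+1)mD)$. For $n=\lfloor q/m\rfloor-d-1$ we have
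$$g\,f^{\,q-m\lfloor q/m\rfloor}\,V^n\subseteq H^0(\kappa+qD).$$
For large $q$ we have $n\tau\ge q(s+d)$. In a regular local ring of dimension $d$, inspection of monomials gives $\mathfrak m^{q(s+d)}\subseteq(\mathfrak m^{s+1})^{[q]}$. Hence
$$\mathbb K\otimes H^0(\kappa+qD)\longrightarrow\bigoplus_i\mathcal O_{x_i}/(\mathfrak m_{x_i}^{s+1})^{[q]}\quad\text{is onto.}\tag{3.1}$$

*Step 3: the Cartier operator.* Let $\mathcal C$ be the $e$-th iterate of the Cartier operator on rational $d$-forms. It is additive, satisfies $\mathcal C(h^q\theta)=h\,\mathcal C(\theta)$, and is compatible with extension of the perfect ground field. At a smooth point it maps the regular forms onto the regular forms.

Applying these facts at each $v\in\mathcal V$ gives
$$\mathcal C\big(H^0(\kappa+qD)\,\eta\big)\subseteq H^0(\kappa+D)\,\eta.$$
At $x_i$, the form $\eta$ is a generator. There $\mathcal C$ maps $\mathcal O_{x_i}\eta$ onto itself, and maps $(\mathfrak m_{x_i}^{s+1})^{[q]}\eta$ into $\mathfrak m_{x_i}^{s+1}\eta$. So (3.1) implies that
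$$\mathbb K\otimes H^0(\kappa+D)\longrightarrow\bigoplus_i\mathcal O_{x_i}/\mathfrak m_{x_i}^{s+1}$$
is onto. By (2.2), $H^0(\kappa+D)$ separates $s$-jets.

Let $K'$ be the field generated by the ratios of its elements. Separation of $1$-jets gives $\Omega_{K/K'}=0$, so $K/K'$ is finite and separable. The last surjection shows that any two distinct $k$-embeddings $K\to\overline K$ differ on $K'$. Hence $K'=K$. ∎

**Proposition 3.2.** *Suppose that $K$ is separably uniruled, and put $t_0=6d+13$. There is a $G$-stable subspace $U\subset K$ such that, for $M=\kappa+D_U$, the space $H^0(M)$ is birational and $M$ is not $t_0$-positive.*

*Proof.* Fix a finite separable extension $K\subseteq F(\xi)$. Define the height of a nonzero finite-dimensional subspace $U\subset K$ by
$$h(U)=-\sum_w\deg(w)\min_{u\in U}w(u),$$
where $w$ runs over the places of $F(\xi)/F$. By the product formula, $h(U)$ is a nonnegative integer.

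By separability, $\eta$ remains nonzero over $F(\xi)$. So $\eta=g\,\mathrm d\xi\wedge\theta$, with $g\in F(\xi)^*$ and $0\neq\theta\in\Omega^{d-1}_{F/k}$. Consequently $\sum_w\deg(w)\,w(\eta)=-2$.

Suppose that $U'=H^0(2\kappa+D_U)$ is nonzero. Each $w$ lies over some $v\in\mathcal V$. Take $u\in U$ with $v(u)$ minimal. For $f\in U'$, the tensor $(f/u)\eta^{\otimes2}$ is regular at $v$, hence at $w$. Thus $-w(f)\le-w(u)+2w(\eta)$, and summing over $w$ gives
$$h(U')\le h(U)-4.\tag{3.2}$$

Call $U$ *large* if it is $G$-stable, birational, and separates $(2d+5)$-jets. Large subspaces exist: take the sum of the $G$-translates of $V^{2d+5}$, with $V$ birational. Choose a large $U$ of minimal height.

Lemma 3.1 with $s=1$ shows that $H^0(M)$ is birational. If $M$ were $t_0$-positive, Lemma 3.1 with $s=2d+5$ would show that $H^0(\kappa+M)=U'$ is large. This contradicts (3.2). ∎

## 4. Derivatives

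In §§4–6 we fix $U$ and $M$ as in Proposition 3.2. Choose $0\ne u_0\in H^0(M)$, and put
$$D(v)=M(v)+v(u_0)\ge0,\qquad R_m=H^0(mD)=u_0^{-m}H^0(mM).$$
Then $R_1$ is birational, $1\in R_1$, and $R_mR_n\subseteq R_{m+n}$.

Choose a separating transcendence basis $y_1,\dots,y_d\in R_1$ of $K/k$. The *Taylor map* is the unique $k$-algebra homomorphism
$$K\to K[[T_1,\dots,T_d]],\qquad f\mapsto\sum_i\partial^{(i)}f\cdot T^i,$$
that is the identity modulo $T$ and sends $y_j$ to $y_j+T_j$. Its coefficients are the Hasse derivatives. Put
$$a=4d+2.$$

**Lemma 4.1.** *There is $b\in K^*$ such that $b^{|i|}\partial^{(i)}R_m\subseteq R_{m+a|i|}$ for all $m$ and $i$.*

*Proof.* Write $\mathrm dy=\mathrm dy_1\wedge\dots\wedge\mathrm dy_d=J\eta$. Choose $0\ne u\in U$, and put $b_0=Ju/u_0$. Since $M=\kappa+D_U$, we have
$$v(\mathrm dy)\le v(b_0)+D(v)\quad\text{for all }v.\tag{4.1}$$
We show that $b=b_0^2$ works.

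Fix $v$. Write $\mathcal O=\mathcal O_v$ and $n=D(v)$, and let $\pi$ be a uniformizer. Choose étale coordinates $x_1,\dots,x_d\in\mathcal O$. Rescaling their Taylor map gives a homomorphism $\varphi:K\to K[[S_1,\dots,S_d]]$ with $\varphi(x_j)=x_j+\pi^nS_j$. It satisfies
$$\varphi(f)\in f+\pi^n(S)\,\mathcal O[[S]]\qquad(f\in\mathcal O).$$
In particular $\varphi(\pi^n)/\pi^n$ is a unit of $\mathcal O[[S]]$. Hence
$$\varphi(R_m)\subseteq\pi^{-mn}\mathcal O[[S]].\tag{4.2}$$

The series $P_j=\pi^n(\varphi(y_j)-y_j)$ therefore lie in $(S)\mathcal O[[S]]$. The linear part of $P=(P_j)$ is the matrix $B=\pi^{2n}(\partial y_j/\partial x_l)$. By (4.1), its determinant $\gamma\neq0$ satisfies
$$v(\gamma)=2dn+v(\mathrm dy)\le(2d+1)n+v(b_0).$$

Since $\gamma B^{-1}$ is integral, the tuple $\gamma^{-1}B^{-1}P(\gamma Z)$ equals $Z$ plus higher terms with coefficients in $\mathcal O$. It is thus invertible under composition over $\mathcal O$. So the equation $P(S)=\gamma^2T'$ has a solution $S(T')$ with coefficients in $\mathcal O$ and no constant term.

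Substitute $S=S(\pi^n\gamma^{-2}T)$ in $\varphi$. The resulting homomorphism sends $y_j$ to $y_j+T_j$, so it is the Taylor map. By (4.2), every $f\in R_m$ satisfies
$$v(\partial^{(i)}f)\ge-mn-2|i|\,v(\gamma)\ge-(m+a|i|)\,n-|i|\,v(b).\qquad∎$$

### Derivatives in both factors

The $2d$ elements $y_j\otimes1$ and $1\otimes y_j$ are étale coordinates on $A$. They give Hasse derivatives $\partial^{(i)}$ for $i=(i',i'')\in\mathbb N^{2d}$, which extend to localizations of $A$. Put
$$A_m=K\otimes R_m,\qquad \mathcal D^{(i)}=(1\otimes b)^{|i''|}\,\partial^{(i)}.$$
The factor $1\otimes b$ is a unit of $A$. Lemma 4.1 gives
$$\mathcal D^{(i)}A_m\subseteq A_{m+a|i|}.\tag{4.3}$$

Let $\mathfrak p\subset A$ be a prime of height $c$, and let $\mathrm{ord}_{\mathfrak p}$ be the order function of the regular local ring $A_{\mathfrak p}$. By the Leibniz rule, $\partial^{(i)}$ lowers $\mathrm{ord}_{\mathfrak p}$ by at most $|i|$.

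Because $k$ is perfect, the cotangent space of $A_{\mathfrak p}$ injects into the fibre of $\Omega_{A/k}$ at $\mathfrak p$. We can therefore select $c$ of the coordinates, say $w_1,\dots,w_c$, and a regular system of parameters $z_1,\dots,z_c$, such that $(\partial z_j/\partial w_l)$ is the identity matrix modulo $\mathfrak p$. Regard $\mathbb N^c$ as the set of multi-indices supported on these coordinates. Then, for $i,j\in\mathbb N^c$ with $|i|=|j|$ and $f\in A_{\mathfrak p}$,
$$\partial^{(i)}(fz^j)\equiv\begin{cases}f&\text{if }i=j,\\0&\text{if }i\ne j\end{cases}\pmod{\mathfrak pA_{\mathfrak p}}.\tag{4.4}$$
This yields the Zariski–Nagata criterion: $\mathrm{ord}_{\mathfrak p}(s)>n$ if and only if $\partial^{(i)}s\in\mathfrak p$ for all $|i|\le n$.

For an integer $t\ge1$, let $I_t\subseteq\Delta$ be the ideal of $A$ generated by
$$\bigcup_{m\ge1}\big(A_m\cap\Delta^{tm}\big).$$
These ideals decrease as $t$ increases. They are stable under the diagonal action of $G$, since $g(R_m)=(u_0/g(u_0))^mR_m$.

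**Lemma 4.2.** *Let $\mathfrak p\supseteq I_t$ be a prime and $n\ge0$. If $s\in A_m$, with $m\geq 1$, satisfies $\mathrm{ord}_\Delta(s)\ge tm+(1+at)n$, then $\mathrm{ord}_{\mathfrak p}(s)>n$.*

*Proof.* For $|i|\le n$, the element $\mathcal D^{(i)}s$ lies in $A_{m+an}$ and has order at least $t(m+an)$ at $\Delta$. Hence it belongs to $I_t\subseteq\mathfrak p$. Apply the criterion above. ∎

## 5. The degree bound

Let $c(t)$ be the height of $I_tA_\Delta$. We have $c(t_0)\le d-1$. Otherwise finitely many of the defining generators of $I_{t_0}$ would generate a $\Delta$-primary ideal. Raising them to powers lying in a common $A_m$ would show that $M$ is $t_0$-positive.

Define $t_{i+1}=t_i+(1+at_i)t_i$, so that $1+at_{i+1}=(1+at_i)^2$. The $d+1$ numbers $c(t_0)\ge\dots\ge c(t_d)$ lie in $\{0,\dots,d-1\}$. Hence $c(t_i)=c(t_{i+1})$ for some $i\le d-1$. Fix such an $i$, and write
$$t=t_i,\qquad t'=t_{i+1},\qquad\lambda=1+at,\qquad c=c(t)=c(t'),\qquad r=d-c\ge1.$$
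Since $1+at_0=24d^2+64d+27\le(11d)^2$, we have
$$\lambda\le(11d)^{2^d}.\tag{5.1}$$
Lemma 4.2 with $n=tm$ gives, for every prime $\mathfrak q\supseteq I_t$,
$$s\in A_m\cap\Delta^{t'm}\ \Longrightarrow\ \mathrm{ord}_{\mathfrak q}(s)>tm.\tag{5.2}$$

Choose a prime $\mathfrak p$ of height $c$ with $I_t\subseteq\mathfrak p\subseteq\Delta$. It is minimal over both $I_t$ and $I_{t'}$.

Let $X\subseteq\mathbb P^\nu_k$ be the model defined by $R_1$. Then $\mathrm{Spec}\,A$ is a localization of $X_K$. Let $W\subseteq X_K$ be the reduced closure of $\mathfrak p$. It is an integral projective $K$-scheme of dimension $r$, and contains the $K$-point $\Delta$. Let $\delta$ be its degree over $K$.

**Proposition 5.1.** $\delta\le(2d\lambda)^d$.

*Proof.* Write $\mathcal O=A_{\mathfrak p}$ and $\mathfrak n=\mathfrak p\mathcal O$. Let $q$ be a large power of $p$. Terms $O(1)$ are bounded independently of $q$.

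*Step 1: there is $g\in A_{cq+O(1)}$ with $g\notin\mathfrak n^{[q]}$ and $\mathfrak ng\subseteq\mathfrak n^{[q]}$.*

If $c=0$, take $g=1$. Otherwise choose finitely many $s_j\in A_{m_j}\cap\Delta^{t'm_j}$ generating $I_{t'}\mathcal O$. This ideal contains $\mathfrak n^{n_0}$ for some $n_0$. By (5.2), $\mathrm{ord}_{\mathfrak p}(s_j)\ge m_j$. Also choose finitely many generators $f_l$ of $\mathfrak n$ in $\bigcup_mA_m$. This is possible because $A$ is a localization of that ring. These choices do not depend on $q$.

Among the products of the $s_j$ that lie outside $\mathfrak n^{[q]}$, take one, $g_1$, with as many factors as possible. Since $\mathfrak n^{cq+1}\subseteq\mathfrak n^{[q]}$, the sum of the corresponding $m_j$ is at most $cq$. Thus $g_1\in A_{cq}$. By maximality, $g_1\mathfrak n^{n_0}\subseteq\mathfrak n^{[q]}$.

Now multiply $g_1$ by as many factors $f_l$ as possible while staying outside $\mathfrak n^{[q]}$. Fewer than $n_0$ factors are used, and the result is the required $g$.

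*Step 2: the derivatives of $g$ are independent.*

Use the notation of (4.4), and let $Q=\{0,\dots,q-1\}^c$. For $i\in Q$, the operator $\partial^{(i)}$ is linear over $q$-th powers, so it preserves $\mathfrak n^{[q]}$. The Leibniz rule has the transposed form
$$z^j\,\partial^{(i)}g=\sum_{l\le i}(-1)^{|l|}\,\partial^{(i-l)}\big(g\,\partial^{(l)}z^j\big).$$
Take $i,j\in Q$ with $|i|\le|j|$. Each term with $|l|<|j|$ lies in $\mathfrak n^{[q]}$, because then $\partial^{(l)}z^j\in\mathfrak n$. By (4.4),
$$z^j\,\partial^{(i)}g\equiv\begin{cases}\pm g&\text{if }i=j,\\0&\text{if }i\ne j\end{cases}\pmod{\mathfrak n^{[q]}}.\tag{5.3}$$

Let $B_q$ be a $K$-linear complement of $A_q\cap\mathfrak p$ in $A_q$. Its nonzero elements are units of $\mathcal O$. Consider the $K$-linear map
$$\bigoplus_{i\in Q}B_q\longrightarrow\mathcal O/\mathfrak n^{[q]},\qquad(e_i)\longmapsto\sum_ie_i\,\mathcal D^{(i)}g.$$
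It is injective. Indeed, choose $j$ with $e_j\ne0$ and $|j|$ maximal, and multiply the sum by $z^j$. By (5.3) the result is a unit times $g$, which is nonzero.

By (4.3), all these sums lie in $A_m$ for some $m=(1+c+ac)q+O(1)$. Moreover $R_1^q\subseteq R_q$, so $\dim_KB_q$ is at least the value at $q$ of the Hilbert function of $W$. Hence
$$\dim_KA_m/(A_m\cap\mathfrak n^{[q]})\ \ge\ q^c\dim_KB_q\ \ge\ \frac{\delta}{r!}\,q^d+O(q^{d-1}).\tag{5.4}$$

*Step 3: an upper bound.*

Put $n=tm+\lambda cq$. Lemma 4.2 gives $A_m\cap\Delta^n\subseteq\mathfrak n^{cq+1}\subseteq\mathfrak n^{[q]}$. So the left side of (5.4) is at most
$$\dim_KA/\Delta^n=\binom{n+d-1}{d}.$$
Since $t(1+c)\le\lambda$, $at\le\lambda$ and $c\le d-1$, we have $n\le2d\lambda q+O(1)$. Letting $q\to\infty$ gives $\delta/r!\le(2d\lambda)^d/d!$. ∎

We have $(2d)^d\le2^{d^2}\le2^{d2^d-1}$. With (5.1), this gives $\delta\le N(d)/2$, and therefore
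$$\delta+r\le N(d).\tag{5.5}$$

## 6. Proof of Theorem D

Fix an algebraically closed field $\mathbb K$ of infinite transcendence degree over $k$. All generic points $K\to\mathbb K$ are conjugate under $\mathrm{Aut}(\mathbb K/k)$. Two generic points $x,y$ define a homomorphism $(x,y):A\to\mathbb K$. Write $x\to_ty$ if it kills $I_t$.

Let $B_t(x)\subseteq X_{\mathbb K}$ be the closure of the zero set of $(x\otimes1)(I_t)$ in $\mathrm{Spec}(\mathbb K\otimes K)$. A generic point $y$ lies in $B_t(x)$ if and only if $x\to_ty$. Both $B_t(x)$ and $B_{t'}(x)$ have local dimension $r$ at $x$.

**Step 1: if $x\to_ty$ and $y\to_tz$, then $x\to_{t'}z$.**

Let $s\in A_m\cap\Delta^{t'm}$. Apply (5.2) to the kernel of $(x,y)$. It shows that $(x\otimes1)(s)\in\mathbb K\otimes R_m$ vanishes to order at least $tm$ at $y$. By (2.2), it is a $\mathbb K$-linear combination of elements $(y\otimes1)(s')$ with $s'\in A_m\cap\Delta^{tm}$. All of these vanish at $z$.

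**Step 2: $B_t(x)$ has a unique irreducible component $Z(x)$ through $x$. If $y$ is generic on $Z(x)$ over $\overline{x(K)}$, then $Z(y)=Z(x)$.**

Put $F=\overline{x(K)}$. Let $Z$ be an $r$-dimensional component of $B_t(x)$ through $x$, and let $y$ be generic on $Z$ over $F$. Let $Z'$ be any component of $B_t(y)$ through $y$, and let $z$ be generic on $Z'$ over $\overline{F(y)}$. The point $y$ specializes to $x$, and $z$ specializes to $y$. So both are generic points in the sense of §2.

Let $Z''$ be the smallest subvariety defined over $F$ that contains $z$. By Step 1, $Z''\subseteq B_{t'}(x)$. Also $Z''$ contains $Z'$, hence $y$, hence $Z$, hence $x$. Thus $\dim Z''\le r$, and so $Z'\subseteq Z''=Z$.

Every component of $B_t(y)$ through $y$ therefore lies in $Z$. One of them has dimension $r$, so $Z$ is the only one. Since $x$ and $y$ are conjugate, uniqueness holds at $x$ as well.

**Step 3: $W$ is geometrically integral and $\mathfrak p$ is $G$-stable.**

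The components of $W_x=W\times_{K,x}\mathbb K$ have dimension $r$ and lie in $B_t(x)$. They are conjugate over $x(K)$, so they all contain $x$. By Step 2, $W_x$ is irreducible with support $Z(x)$.

This holds for every choice of $\mathfrak p$. Hence $\mathfrak p$ is the unique prime of height $c$ between $I_t$ and $\Delta$, and it is $G$-stable.

The multiplicity of $W_x$ along $Z(x)$ is a power of $p$ dividing $\delta$. Since $\delta\le N(d)<p$, it equals $1$. So the function field of $W$ is separable over $K$, and $W_x=Z(x)$ as schemes.

**Step 4: the field $K_1$.**

Let $K_1\subseteq K$ be the field of definition, over $k$, of the homogeneous ideal of $W\subseteq\mathbb P^\nu_K$. It is generated by the entries of the reduced echelon bases of the graded pieces of that ideal. Write $W=W_1\times_{K_1}K$. Then $W_1$ is geometrically integral, of dimension $r$ and degree $\delta$.

Take $x,y,F$ as in Step 2. Since $W_x=W_y$, uniqueness of reduced echelon bases shows that $x$ and $y$ agree on $K_1$. Hence $y(K_1)\subseteq F$, and
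$$\mathrm{trdeg}(K/K_1)\ge\mathrm{trdeg}(F(y)/F)=r.$$
The coordinates of the point $\Delta\in W_1(K)$ generate $K$. This point must therefore lie over the generic point of $W_1$, and $K=K_1(W_1)$. So $K/K_1$ is regular of transcendence degree $r\ge1$.

We claim that
$$K_1=\{f\in K: f\otimes1-1\otimes f\in\mathfrak p\}.$$
Since $\mathfrak p=\ker(x,y)$, the right side is the set of $f$ with $x(f)=y(f)$. It contains $K_1$. Conversely, suppose $y(f)=x(f)\in F$. The argument above then gives $\mathrm{trdeg}(K/K_1(f))\ge r$. So $f$ is algebraic over $K_1$, and hence lies in $K_1$. This proves the claim, and shows that $K_1$ is $G$-stable.

Finally, let $E\subset K$ be the $K_1$-span of $H^0(M)=u_0R_1$. It is $G$-stable, and it defines the embedding of $W_1$ in its linear span. A nondegenerate geometrically integral projective variety has degree greater than its codimension. Hence $\dim_{K_1}E\le\delta+r$, and (5.5) completes the proof. ∎

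## 7. Finite $p$-groups

In the situation of Theorem D, write $N=N(d)$.

**Lemma 7.1.** *Let $e_0,\dots,e_n$ be a basis of $E$. Let $F$ be generated over $K_1$ by some of the ratios $e_j/e_0$. Then the algebraic closure of $F$ in $K$ has degree at most $N$ over $F$.*

*Proof.* Adjoin to $F$ further ratios that form a transcendence basis of $K/F$, and call the result $F'$. The extension $K/F'$ comes from a generically finite linear projection of a variety of degree at most $N$. So $[K:F']\le N$ by Bézout's theorem. The lemma follows because $F'/F$ is purely transcendental. ∎

### The inequality in Theorem A

We may assume that $k$ is algebraically closed. We use induction on $d$, the case $d=0$ being trivial. Note that $\ell(G)\le\ell(G_0)+\ell(G/G_0)$ for every normal subgroup $G_0$.

Apply Theorem D to $K=k(X)$. Put $r=\mathrm{trdeg}(K/K_1)$, and let $G_0$ be the kernel of the action on $K_1$. Since $K/K_1$ is separable, $K_1$ is SRC. By induction, $\ell(G/G_0)\le d-r$.

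The $p$-group $G_0$ acts $K_1$-linearly on $E$. So $E$ has a basis with $(g-1)e_j\in\langle e_0,\dots,e_{j-1}\rangle$ for all $g\in G_0$. Put $y_j=e_j/e_0$ and $F_j=K_1(y_1,\dots,y_j)$. Each $F_j$ is $G_0$-stable; let $G_j$ be the kernel of the action of $G_0$ on it.

The map $g\mapsto g(y_j)-y_j$ embeds $G_{j-1}/G_j$ in the additive group of $F_{j-1}$. This quotient is therefore elementary abelian. If $y_j$ is algebraic over $F_{j-1}$, Lemma 7.1 gives
$$|G_{j-1}/G_j|\le[F_j:F_{j-1}]\le N<p,$$
so the quotient is trivial. Exactly $r$ of the steps are transcendental, and $G_n=1$. Hence $\ell(G_0)\le r$, and $\ell(G)\le d$. ∎

### The converse

The following construction works for every $p$. It is a version of the Artin–Schreier towers behind the upper bounds of [Le] and [Ta].

**Proposition 7.2.** *Let $V$ be a faithful representation of a finite $p$-group $G$ over a field $k$ of characteristic $p$. Assume that $k$ is infinite or $G$ is cyclic. Then $k(V)$ contains a $G$-stable purely transcendental extension $F/k$ of transcendence degree $\ell(G)$, with faithful action, such that $k(V)/F$ is separable.*

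*Proof.* Put $L=k(V)$. Triangularizing $V$, as above, shows that $\ell(G)\le\dim V$. We construct $x_1,\dots,x_{\ell(G)}\in L$ with linearly independent differentials in $\Omega_{L/k}$. Each field $F_i=k(x_1,\dots,x_i)$ will be $G$-stable, and $G$ will act on it with kernel $\Phi^i$.

Suppose $F_i$ has been constructed, with $i<\ell(G)$. Put
$$\Gamma=G/\Phi^i,\qquad\widetilde\Gamma=G/\Phi^{i+1},\qquad Q=\Phi^i/\Phi^{i+1}.$$
There is a $\Gamma$-equivariant additive embedding $\iota:Q\to F_i$. If $k$ is infinite, the normal basis theorem shows that $F_i$ is a free $\mathbb F_p[\Gamma]$-module of infinite rank, and every finite module embeds in such a module. If $G$ is cyclic, use $Q\cong\mathbb F_p\subseteq F_i$.

Since $H^2(\Gamma,F_i)=0$, the inflation–restriction sequence shows that $\iota$ extends to a cocycle $\gamma:\widetilde\Gamma\to F_i$. By additive Hilbert 90, there is $x\in L^{\Phi^{i+1}}$ with $g(x)-x=\gamma(g)$ for all $g$. The field $F_i(x)$ is $G$-stable, with kernel $\Phi^{i+1}$.

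We may add to $x$ any element of $L^G$. The differentials of such elements span $\Omega_{L/k}$, whose dimension exceeds $i$. So we can make $\mathrm dx$ independent of $\mathrm dx_1,\dots,\mathrm dx_i$. Set $x_{i+1}=x$.

The elements $x_1,\dots,x_{\ell(G)}$ extend to a separating transcendence basis of $L/k$. Thus $F=F_{\ell(G)}$ has the required properties. ∎

For infinite $k$, this embeds $G$ in $\mathrm{Cr}_{\ell(G)}(k)$, and hence in $\mathrm{Cr}_d(k)$ for all $d\ge\ell(G)$. This completes the proof of Theorem A.

### Proof of Theorem B

Proposition 7.2 gives the upper bound. Conversely, suppose that $G$ acts faithfully on $F\subseteq k(V)$ and that $k(V)/F$ is separable. Then $\bar k(V)/\bar kF$ is separable, so $\bar kF$ is SRC. If $d=\mathrm{trdeg}_kF$ were less than $\ell(G)$, we would have $p>N(d)$, contradicting Theorem A. ∎

## 8. The Jordan property

We use the following published results.

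* **Larsen–Pink** [LP, Theorem 0.4]. There is a constant $J(n)$, independent of the field $k$ of characteristic $p$, with the following property. Every finite $\Gamma\subset\mathrm{GL}_n(k)$ has a normal abelian subgroup of order prime to $p$ and index at most $J(n)|\Gamma|_p^3$.
* **Collins** [Co]. For $n\ge71$, every finite subgroup of $\mathrm{GL}_n(\mathbb C)$ has a normal abelian subgroup of index at most $(n+1)!$. The same holds in characteristic $p$ for groups of order prime to $p$, since their representations lift to characteristic zero.
* **Chermak–Delgado** [Is, Theorem 1.41]. A finite group with an abelian subgroup of index $j$ has a characteristic abelian subgroup of index at most $j^2$.

**Proposition 8.1.** *Let $k$ be algebraically closed of characteristic $p>N\ge N(d)$, and put $J=J(N)$. Let $K/k$ be SRC of transcendence degree $d$, and let $G\subset\mathrm{Aut}_k(K)$ be finite. Then $G$ has a subgroup $H$ of order prime to $p$ and index at most $(NJ)^d|G|_p^3$ that preserves a valuation ring of $K/k$ with residue field $k$. Every such $H$ is abelian.*

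*Proof.* We use induction on $d$, the case $d=0$ being trivial. Take $K_1$ and $E$ from Theorem D, and let $\overline G$ be the image of $G$ in $\mathrm{Aut}_k(K_1)$. Induction gives a subgroup $\overline H\subseteq\overline G$ and a valuation ring $(\mathcal O_1,\mathfrak m_1)$ of $K_1$. Let $G'\subseteq G$ be the preimage of $\overline H$. Then
$$[G:G']\le(NJ)^{d-1}|\overline G|_p^3,\qquad|G'|_p\,|\overline G|_p=|G|_p.$$

Let $\Lambda\subset E$ be the $\mathcal O_1$-span of the $G'$-orbit of a basis. It is finitely generated and torsion-free, hence free, of rank at most $N$. We obtain a $k$-linear representation $\rho$ of $G'$ on $\Lambda/\mathfrak m_1\Lambda$. Its image $\Gamma$ has an abelian subgroup $\Gamma_0$ of order prime to $p$ and index at most $J|\Gamma|_p^3$.

Let $P$ be the kernel of $\rho^{-1}(\Gamma_0)\to\Gamma_0\times\overline H$. It acts faithfully and $\mathcal O_1$-linearly on $\Lambda$, and trivially modulo $\mathfrak m_1$. It is therefore a $p$-group. By the Schur–Zassenhaus theorem it has a complement $H'$ in $\rho^{-1}(\Gamma_0)$. The order of $H'$ is prime to $p$, and
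$$[G':H']\le J|\Gamma|_p^3\,|P|\le J|G'|_p^3.$$

The space $\Lambda/\mathfrak m_1\Lambda$ has a basis of $H'$-eigenvectors. By averaging, it lifts to a basis $e_0,\dots,e_n$ of $\Lambda$ consisting of eigenvectors with eigenvalues in $k^*$. Choose a transcendence basis $y_1,\dots,y_r$ of $K/K_1$ among the ratios $e_j/e_0$. Put $F=K_1(y_1,\dots,y_r)$. By Lemma 7.1, $[K:F]\le N$.

The lexicographic valuation of $F/K_1$ in the $y_j$ has residue field $K_1$. Composing it with $\mathcal O_1$ gives an $H'$-stable valuation ring of $F$ with residue field $k$. This ring has at most $N$ extensions to $K$, all with residue field $k$. Let $H\subseteq H'$ be the stabilizer of one of them. Its index in $G$ satisfies the stated bound.

It remains to see that $H$ is abelian. Being finite, $H$ acts trivially on the ordered value group. For $f\in K^*$, the residue of $h(f)/f$ therefore defines a character $\chi_f:H\to k^*$. If $h\ne1$, Kummer theory gives $f$ with $h(f)=\zeta f$ for a root of unity $\zeta\ne1$. So the characters $\chi_f$ have trivial common kernel, and $H$ is abelian. ∎

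### Proof of Theorem C

We may assume that $k$ is algebraically closed. Put $N=N(d)$.

In characteristic $p>N$, Proposition 8.1 gives the first assertion with $J_d=(N\,J(N))^d$. Apply the Chermak–Delgado theorem and take the prime-to-$p$ part. This gives a normal abelian subgroup of order prime to $p$ and index at most $J_d^2|G|_p^7$. Part 1 follows.

If $p\nmid|G|$, Collins's theorem lets us take $J=(N+1)!$ throughout the proof of Proposition 8.1, since $N\ge484$ for $d\ge1$. We obtain an abelian subgroup of index at most $((N+2)!)^d$, and a normal one of index at most $((N+2)!)^{2d}$.

Now suppose that $\operatorname{char}k=0$. Replace $X$ by a smooth affine model on which $G$ acts regularly and freely. Spread out $X$, the action, and the map $Y\times\mathbb P^1\dashrightarrow X$ over a finitely generated subring of $k$. After localizing this ring, the fibres of $X$ and $Y$ are geometrically integral, the action is free, and the map to $X\times X$ is generically smooth on each fibre. A geometric fibre of characteristic greater than $\max(N,|G|)$ is then an SRC variety of dimension $d$ with a faithful $G$-action. The previous case applies. ∎

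## 9. The two restrictions

**Small characteristic.** Sections 3–5 hold for every $p$. In the proof of Theorem D, the hypothesis $p>N(d)$ is used only in Step 3 of §6, to show that the fibres are geometrically reduced. This is what makes the base SRC and permits induction. The hypothesis is used once more in §7, to obtain the sharp bound $\ell(G)\le d$.

**Inseparable compressions.** Separability enters through the height inequality (3.2), and Theorem D is false without it.

Indeed, let $p$ be odd and $q=p^e$. The Fermat surface of degree $q+1$ is unirational [Shi] and carries a faithful action of the simple group $\mathrm{PSU}_4(q)$. As $e\to\infty$, its geometric genus is unbounded, so it has no model of bounded degree. For large $e$ the group acts faithfully on no curve of bounded genus, so there is no invariant pencil with fibres of bounded degree either. A proof of Ledet's original conjecture therefore needs a further argument for inseparably unirational varieties.
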